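# Uninorm logic is decidable: UL, IUL, MTL and IMTL are coNEXPTIME-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that uninorm logic UL and involutive uninorm logic IUL are decidable. More precisely, theoremhood and finite consequence are coNEXPTIME-complete for UL, IUL, the monoidal t-norm logic MTL, and its involutive extension IMTL. The lower bound holds for every logic between the logic of all residuated chains and IMTL, including the logic of pseudo-uninorms. The main tool is a separation theorem: a 2-asummable subset of $\mathbb N^n$ and its complement have disjoint convex hulls on every residue class modulo some $k\le 2n$.

## 1. Introduction

A *residuated chain* is a totally ordered monoid $(A,\cdot,1)$ with operations satisfying
$$ab\le c\iff a\le c/b\iff b\le a\backslash c.$$
In the commutative case we write $b\to c$ for $c/b$.

A *UL-chain* is a commutative residuated chain with bounds $\bot,\top$ and an arbitrary constant $f$. It is an *IUL-chain* if $\neg\neg a=a$ for all $a$, where $\neg a=a\to f$. It is an *MTL-chain* if $1=\top$ and $f=\bot$, and an *IMTL-chain* if it is both.

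A formula *holds* under a valuation if its value is at least $1$. In each of the four logics, $T\vdash\varphi$ if and only if $\varphi$ holds under every valuation in a corresponding chain under which $T$ holds [EG, MM].

### Previous results

Much work has gone into showing that such logics are complete for chains on $[0,1]$. Metcalfe and Montagna [MM] proved this for UL. Wang proved it for IUL [W2] and for the logic $\mathbf{HpsUL}^*$ of pseudo-uninorms [W1]. These theorems give no method for deciding validity.

- Decidability of UL is recorded as an open problem in [BLR, §6]. I know of no earlier decision procedure for UL or IUL.
- MTL is decidable, by a result of Ono following Blok and van Alten. Its complexity is a long-standing question; see [BLR, §1] and [H]. Balasubramanian, Lang and Ramanayake [BLR] gave the first upper bound, which was hyper-Ackermannian. Balasubramanian, Greati and Ramanayake [BGR] improved it to Ackermannian in 2026.
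- The best earlier lower bound I know for these logics is coNP-hardness [H].

### New results

**Theorem A.** For each of UL, IUL, MTL and IMTL, the problem whether $T\vdash\varphi$, for finite $T$, is in coNEXPTIME.

**Theorem B.** From an instance of Succinct 3SAT one can compute in polynomial time a formula $\Psi$ in the connectives $\wedge,\vee,\cdot,/,1$ such that:

1. if the instance is satisfiable, then $\Psi$ fails in an IMTL-chain;
2. otherwise, $\Psi$ is valid in all residuated chains, commutative or not.

Succinct 3SAT is NEXPTIME-complete [P, Ch. 20], so we obtain the following.

**Corollary.** Theoremhood and finite consequence in UL, IUL, MTL and IMTL are coNEXPTIME-complete. Theoremhood in $\mathbf{HpsUL}^*$ is coNEXPTIME-hard.

In particular, by the nondeterministic time hierarchy theorem, MTL is not in coNP.

Section 2 proves the separation theorem. Section 3 uses it to decide a class of infinite constraint systems on $\mathbb N^n$. Section 4 deduces Theorem A. Section 5 proves Theorem B and does not depend on Section 3.

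## 2. A separation theorem

Throughout, $0\in\mathbb N$. For $D\subseteq\mathbb N^n$ we write $O=\mathbb N^n\setminus D$, and regard $D$ and $O$ as two colours. Call $D$ *2-asummable* if
$$(D+D)\cap(O+O)=\varnothing .$$
The term comes from threshold logic, where this condition is known to be weaker than linear separability [Mu].

Let $D$ be 2-asummable. Call $d\in\mathbb Z^n$ *rising* if there is no $y\in O$ with $y+d\in D$. The following facts are immediate.

- Every vector in $O-D$ is rising.
- For every $d$, at least one of $d$ and $-d$ is rising.
- An integral midpoint of two points of one colour has that colour.

From now on, $k$ is the least power of two with $k\ge n+1$. Thus $k\le2n$. A *class* is a coset of $k\mathbb Z^n$ in $\mathbb Z^n$.

**Theorem 1.** If $D$ is 2-asummable, then $\operatorname{conv}(D\cap c)\cap\operatorname{conv}(O\cap c)=\varnothing$ for every class $c$.

*Proof.* Otherwise $0\in\operatorname{conv}((O\cap c)-(D\cap c))$. By Carathéodory's theorem, $0$ is a rational convex combination of at most $n+1$ such differences. Splitting coefficients and clearing denominators gives
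$$\sum_{i=1}^k m_i(y_i-x_i)=0,\qquad x_i\in D\cap c,\quad y_i\in O\cap c,$$
with positive integers $m_i$.

Put $d_i=(y_i-x_i)/k\in\mathbb Z^n$. The sequence $x_i,x_i+d_i,\dots,y_i$ passes from $D$ to $O$, so $d_i$ is rising.

Let $\bar x$ and $\bar y$ be the averages of the $x_i$ and of the $y_i$. They are obtained by repeatedly taking integral midpoints, so $\bar x\in D$ and $\bar y\in O$. For all $s_1,\dots,s_k\in[0,1]$ we have
$$\bar y-\sum_i s_id_i=\frac1k\sum_i\bigl((1-s_i)y_i+s_ix_i\bigr)\ge0. \tag{1}$$

Let $\tau$ increase through $[0,1)$ and follow the lattice point
$$\bar y+\sum_i\lfloor\tau m_i\rfloor d_i=\bar y-\sum_i\bigl(\tau m_i-\lfloor\tau m_i\rfloor\bigr)d_i .$$
When several floors jump together, perform the jumps one at a time. Every point visited has the form (1), so it lies in $\mathbb N^n$. Every step is rising, so the walk stays in $O$. But it ends at $\bar y+\sum_i(m_i-1)d_i=\bar x\in D$, a contradiction. ∎

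## 3. Balanced systems

Fix $n\ge2$. A *rule* is a list $(a_1,\dots,a_p;\,b_1,\dots,b_q)$ of vectors in $\mathbb N^n$, where $p,q\in\{1,2\}$. A *tuple* for this rule consists of points $x_i\ge a_i$ and $y_j\ge b_j$ of $\mathbb N^n$. Its *defect* is
$$\sum_i(x_i-a_i)-\sum_j(y_j-b_j).$$

A *balanced system* consists of finite sets $P^+,P^-\subseteq\mathbb N^n$ and finitely many rules, one of which is $(0,0;0,0)$.

For a subspace $V\subseteq\mathbb R^n$, a *$V$-violation* of $D$ is a tuple for one of the rules with defect in $V$, all $x_i\in D$, and all $y_j\in O$. A *solution* is a set $D$ that contains $P^+$, avoids $P^-$, and has no $\{0\}$-violation. The rule $(0,0;0,0)$ says exactly that $D$ is 2-asummable.

**Theorem 2.** Solvability of balanced systems is in NEXPTIME.

We show that a solvable system has a solution described by linear inequalities of exponential bit length.

### 3.1 Polyhedral preliminaries

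Let $r\ge n$ be an integer bounding all entries of the system. An *$r$-cell* is the set of points of $\mathbb N^n$ satisfying a system of linear inequalities whose coefficients and constants are integers of absolute value at most $r$.

A quantity is *small* if it is bounded by $r^{n^{O(n)}}$, with an absolute implied constant. A vector, linear form or cell is small if its entries or coefficients are.

We use two standard facts; see [S, Chs. 10, 16, 17]. Neither bound depends on the number of inequalities.

**(P)** A nonempty $r$-cell has the form $X+\mathbb NG$. Here $X$ is a finite subset of the cell, and $G$ is a finite set of integer generators of the recession cone of its defining polyhedron in $\mathbb R_{\ge0}^n$. All entries in $X$ and $G$ are at most $r^{O(n)}$.

Indeed, Cramer's rule bounds the vertices and the ray generators. Write a lattice point as a convex combination of vertices plus a nonnegative combination of at most $n$ ray generators. Then subtract the integer parts of the latter coefficients.

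**(L)** Consider finitely many homogeneous linear inequalities $g_i(z)\le0$ and finitely many linear *test forms*, in $N$ unknowns, with integer coefficients bounded by $H\ge2$. For some $R=(NH)^{O(N)}$, one of the following holds.

- **(a)** There is an integer solution with entries bounded by $R$ at which some test form is nonzero.
- **(b)** Whenever $\delta\ge0$ and all $g_i(z)\le\delta$, every test form has absolute value at most $R\delta$ at $z$.

Indeed, by Cramer's rule the solution cone has integer generators bounded by $R$. If a test form vanishes on all of them, then by Farkas' lemma both it and its negative are nonnegative combinations of the $g_i$. We may use linearly independent $g_i$, and Cramer's rule then bounds the coefficients.

### 3.2 The induction

For a subspace $V$, the *fibre* of $x\in\mathbb N^n$ is $(x+V)\cap\mathbb N^n$. A fibre is *near* if it meets $[0,r]^n$, and *mixed* if it contains both colours. A solution is *$(V,r)$-controlled* if:

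- **(C1)** $V$ is spanned by vectors in $\{0,\dots,r\}^n$;
- **(C2)** every point of every $V$-violation lies in a near fibre;
- **(C3)** every point outside the near fibres lies in a monochromatic $r$-cell that meets no mixed fibre.

Near fibres are then small cells. Mixed fibres are near, because points $x\in D$ and $y\in O$ in one fibre give the $V$-violation $(x,x;y,y)$. Every solution is $(\mathbb R^n,r)$-controlled.

**Lemma 3.** Let $D$ have the least number of mixed fibres among the $(V,r)$-controlled solutions, and suppose this number is positive. Then there are a solution $D'$, a small integer linear form $\ell$ that is not identically zero on $V$, and a small integer $L\ge0$ such that:

1. $D'$ agrees with $D$ outside the mixed fibres of $D$;
2. in each mixed fibre of $D$, each of the sets $\{\ell>L\}$ and $\{\ell<-L\}$ is monochromatic for $D'$;
3. for $W=V\cap\ker\ell$, every point of every $W$-violation of $D'$ lies in a near $V$-fibre and satisfies $|\ell|\le L$.

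We prove Lemma 3 in §§3.3–3.5.

*Proof of Theorem 2 from Lemma 3.* In the situation of the lemma, put $V'=\operatorname{span}(W\cap\mathbb N^n)$. We claim that $D'$ is $(V',r')$-controlled for some small $r'\ge r$.

Condition (C1) follows from (P). Next apply (P) to the intersection of a near $V$-fibre with $\{\ell=j\}$, where $|j|\le L$. Each point of this intersection is a small point of $\mathbb N^n$ plus an element of $W\cap\mathbb N^n$. Its $V'$-fibre is therefore near, for a suitable small $r'$. With item 3 this gives (C2).

Every other point is of one of three kinds:

- it lies outside the near $V$-fibres, and so in a cell given by the old (C3);
- it lies in a near $V$-fibre that is not mixed for $D$;
- it lies in one of the sets in item 2.

In each case the set named is a small cell that is monochromatic for $D'$ and meets no mixed $V'$-fibre. This gives (C3).

Start with $V=\mathbb R^n$ and iterate. Since $\dim V'<\dim V$, after at most $n$ rounds we reach a controlled solution with no mixed fibre. Hence a solvable system has a solution $D$ such that
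$$\text{every point lies in a monochromatic }r^*\text{-cell},\qquad r^*=r^{n^{O(n^2)}}. \tag{2}$$

*A short description of $D$.* For each class $c$ we construct a list of at most $n+1$ integer affine forms, ending with a nonzero constant. A point of $c\cap\mathbb N^n$ will belong to $D$ exactly when the first form not vanishing at it is negative.

Let $E$ be the set of points of $c\cap\mathbb N^n$ where all forms chosen so far vanish. If $E$ is empty or monochromatic, append the appropriate constant $\pm1$ and stop. Otherwise, by Theorem 1 and proper separation of convex sets, some affine form is nonpositive on $E\cap D$, nonnegative on $E\cap O$, and not identically zero on $E$.

Let $\rho\ge r^*$ bound the coefficients of the earlier forms. Substitute $x=c_0+ky$, where $c_0\in c\cap[0,k)^n$. By (2) and (P), each of $E\cap D$ and $E\cap O$ is a finite union of sets $x+\mathbb NG$ with entries at most $\rho^{O(n)}$. The sign conditions on the new form are thus linear inequalities on its values at these $x$, and on the values of its linear part on these $G$. Take the same values as test forms in (L). We obtain a suitable integer form with coefficients at most $\rho^{O(n^2)}$. Appending it lowers the affine dimension of $E$.

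So $D$ is described by $k^n$ lists whose coefficients have $n^{O(n^2)}\log r$ bits.

*The algorithm.* Guess such lists and check $P^+$ and $P^-$. To look for a violation, enumerate a rule and, for each of its at most four points, a class and the position and sign of the first nonvanishing form. There are exponentially many choices. Each gives an integer program with at most $4n$ variables and exponential bit length. Feasibility of an integer program in $m$ variables is decidable in time $m^{O(m)}$ times a polynomial in its bit length [Ka]. The verification therefore takes deterministic exponential time. ∎

### 3.3 Notation for Lemma 3

Put $\Lambda=V\cap\mathbb Z^n$ and $K=V\cap\mathbb N^n$. Let $F$ be the set of coordinates that are not identically zero on $V$. It is nonempty because there is a mixed fibre. Coordinates outside $F$ are constant on fibres.

The *depth* of $x$ is $\min_{i\in F}x_i$. A vector of $V$ is *interior* if it has positive depth. We often use the following observation. If a point of a tuple is replaced by a point of depth at least $r$ in the same fibre, the result is still a tuple for the same rule.

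Choose a representative in $[0,r]^n$ for each near fibre. Write $\hat x$ for the representative of the fibre of $x$.

Exchanging the two colours, the two sides of every rule, and $P^+$ with $P^-$ preserves all our definitions. So it is enough to consider two cases.

- **Case I.** Every interior vector of $K$ is rising.
- **Case II.** There are interior $h^+,h^-\in K$ with $h^+\in O-D$ and $-h^-\in O-D$.

Indeed, if Case I and its dual both fail, we are in Case II.

### 3.4 Case I

In this case:
$$\text{if }y\in O,\ x\text{ is in the fibre of }y,\text{ and }x_i>y_i\text{ for all }i\in F,\text{ then }x\in O. \tag{3}$$
Choose a small interior $h\in k\Lambda$. For $x$ in a near fibre put
$$\sigma(x)=\min\{s\in\mathbb N:\hat x+sh\in O\}\in\mathbb N\cup\{\infty\}.$$
By (3), $\sigma$ is finite on every near fibre that meets $O$.

**Step 1. Every $V$-violation of $D$ satisfies**
$$\sigma(x_i)\le\sum_j\sigma(y_j)+10r\quad\text{for all }i. \tag{4}$$

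Take $p=q=2$; in the other cases omit the absent terms. Suppose that $\sigma(x_1)>s$, where $s=\sigma(y_1)+\sigma(y_2)+10r$. Put
$$x_1'=\hat x_1+sh\in D,\qquad y_2'=\hat y_2+(\sigma(y_2)+r)h\in O.$$
Define $y_1'$ so that $(x_1',x_2;y_1',y_2')$ has defect zero. Then $y_1'\in y_1+\Lambda$.

In each coordinate of $F$, the vector $y_1'$ exceeds $\sigma(y_1)h$ by at least $7r$. So $y_1'\ge b_1$, and (3) applied to $\hat y_1+\sigma(y_1)h$ gives $y_1'\in O$. This is a $\{0\}$-violation of $D$, which is impossible.

**Step 2. There is a small integer $M\ge10r$ such that $\sigma$ takes no value in $(M,3M]$.**

By Cramer's rule there is an integer $H=r^{O(n)}$ with the following property. Any $n+2$ points of $\{0,\dots,r\}^n$ have a nontrivial integer affine dependence whose coefficients have absolute values summing to at most $H$.

Put $M_j=10r(3H)^j$ for $0\le j\le(n+1)k^n$. These numbers are small. Suppose that for every $j$ some representative $z_j$ has $\sigma_j:=\sigma(z_j)\in(M_j,3M_j]$.

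Some $n+2$ of the $z_j$ lie in one class $c$. Their dependence gives an equality of convex combinations $\sum\lambda_jz_j=\sum\mu_jz_j$ with disjoint supports. We may assume that the largest index $m$ in either support has $\lambda_m\ge1/H$. Then
$$\sum\lambda_j(\sigma_j-1)\ge M_m/H=3M_{m-1}\ge\sum\mu_j\sigma_j .$$
So, for some real $s\ge0$,
$$\sum\lambda_j\bigl(z_j+(\sigma_j-1)h\bigr)=\sum\mu_j\bigl(z_j+(\sigma_j+s)h\bigr).$$
The left side is in $\operatorname{conv}(D\cap c)$ and the right side is in $\operatorname{conv}(O\cap c)$. This contradicts Theorem 1.

**Step 3. The new solution.**

Let $D'$ be the union of $D$ and all near fibres with $\sigma>M$. These fibres meet $D$, so item 1 of the lemma holds. Points of $P^-$ have $\sigma\le r+1$ by (3), so $D'$ avoids $P^-$.

Let $E$ be the set of points of $D$ in near fibres with $\sigma\le M$. Consider a $V$-violation of $D'$. Replace each $x_i\in D'\setminus D$ by $\hat x_i+rh\in D$. This gives a $V$-violation of $D$ in the same fibres, so all these fibres are near.

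Since $y_j\notin D'$, we have $\sigma(y_j)\le M$. By (4), $\sigma(x_i)\le3M$, and Step 2 gives $\sigma(x_i)\le M$. So no replacement was made. Thus every $V$-violation of $D'$ is a $V$-violation of $D$ with all $x_i\in E$. In particular, $D'$ is a solution.

**Step 4. Some coordinate in $F$ has a small bound on $E$.**

By (3), all points of $E$ have small depth. For $u,v\in\mathbb N^n$, write $u\preceq v$ if $x+v\in D$ implies $x+u\in D$ for all $x\in\mathbb N^n$. This is a preorder. It is total because $v-u$ or $u-v$ is rising.

Suppose that for each $i\in F$ there is $x^i\in E$ whose $i$th coordinate exceeds $B$. Apply (P) and reduce the coefficients of the generators modulo $|F|$. This gives
$$x^i=z^i+|F|u^i,$$
where $z^i\in\mathbb N^n$ is small and $u^i\in K$.

Let $u^j$ be $\preceq$-greatest among the $u^i$. In $x^j$, replace the $|F|$ copies of $u^j$, one at a time, by the vectors $u^i$. We obtain $z^j+\sum_iu^i\in E$. The depth of this point is at least $(B-\max_i\|z^i\|_\infty)/n$. This is impossible for a suitable small $B$.

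Let $\ell$ be a coordinate in $F$ that is bounded by $B$ on $E$, and put $L=2B+r$. Item 2 of the lemma follows. In a $W$-violation of $D'$, Step 3 gives $\ell(x_i)\le B$. Since $\ell$ vanishes on the defect, also $\ell(y_j)\le L$. This proves item 3.

### 3.5 Case II

**Step 1. There is a real linear form $w$, not identically zero on $V$, that is nonnegative on $C=(O-D)\cap V$.**

Otherwise $C$ generates $V$ as a convex cone. Let $g$ be one of finitely many generators of the monoid $K$. For some integer $m>0$, both $mg$ and $-mg$ are sums of vectors of $C$, and these vectors are rising.

If $x$ is deep enough, the corresponding walks between $x$ and $x+mg$ stay in $\mathbb N^n$. So $x$ and $x+mg$ have the same colour. As $g$ or $-g$ is rising, $x+g$ has that colour too. Hence $x+K$ is monochromatic for all sufficiently deep $x$.

For $x,y$ in one fibre, the sets $x+K$ and $y+K$ meet. So all sufficiently deep points of a fibre have the same colour. But adding multiples of $h^+$ and $h^-$ produces arbitrarily deep points of both colours in any mixed fibre. This contradiction proves Step 1.

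Since $w(h^-)\le0\le w(h^+)$, there is an interior real vector $z\in V$ with $w(z)=0$. Fix any $e\in\Lambda$ with $\varepsilon:=w(e)>0$, and put $\eta=(nk+1)\varepsilon$. We have the following approximation property.

**(∗)** Let $x\in\mathbb N^n$ and $s\in\mathbb R$, and prescribe any depth. For all large $N$, the point $u=x+se+Nz$ is a convex combination of points $x'\in(x+k\Lambda)\cap\mathbb N^n$ that have at least that depth and satisfy $|w(x')-w(u)|<\eta$.

To see this, extend $e$ to a basis $(e_i)$ of $V$ inside $\Lambda$. Subtract multiples of $e$ from the other basis vectors to arrange $|w(e_i)|\le\varepsilon$. Write $u-x$ in the basis $(ke_i)$, and round its coefficients up and down in all ways.

Define
$$\theta(x)=\sup\{w(x'):x'\in D\text{ lies in the fibre of }x\}.$$
By (∗) and Step 1, $\theta$ is $+\infty$ on fibres inside $D$, is $-\infty$ on fibres inside $O$, and is finite on mixed fibres. Moreover,
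$$w\le\theta\text{ on }D,\qquad w\ge\theta\text{ on }O. \tag{5}$$

**Step 2. Suppose a tuple has defect in $V$, all $\theta(x_i)>-\infty$, and all $\theta(y_j)<\infty$. Then all its points lie in mixed fibres, and**
$$\sum_i\theta(x_i)-\sum_j\theta(y_j)-w\Bigl(\sum_ia_i-\sum_jb_j\Bigr)\le6\eta. \tag{6}$$

Take any real numbers $\alpha_i\le\theta(x_i)$ and $\beta_j\ge\theta(y_j)$. If $q=2$, use (∗) to choose $y_2'$ of depth at least $r$ in the fibre of $y_2$, with $\beta_2<w(y_2')<\beta_2+2\eta$. Then choose $x_i'$ in the fibre of $x_i$ with $\alpha_i-2\eta<w(x_i')<\alpha_i$.

Define $y_1'$ by requiring defect zero. If the $x_i'$ are deep enough, this is a tuple, and $y_1'$ lies in the fibre of $y_1$. By (5), $x_i'\in D$ and $y_2'\in O$. Since $D$ is a solution, $y_1'\in D$, and so $w(y_1')\le\beta_1$.

This gives (6) with $\alpha_i,\beta_j$ in place of the values of $\theta$. As these numbers were arbitrary, both assertions follow.

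**Step 3. For each class $c$ there is a real affine form $A_c$ such that $|A_c(x)-\theta(x)|\le\eta$ for all representatives $x\in c$ of mixed fibres.**

Otherwise Farkas' lemma gives convex combinations $\sum\lambda_xx=\sum\mu_xx$ of these representatives with
$$2\gamma:=\sum\lambda_x\theta(x)-\sum\mu_x\theta(x)>2\eta.$$
Choose $u_x,v_x\in x+\mathbb Re+Nz$ with $w(u_x)=\theta(x)-\gamma$ and $w(v_x)=\theta(x)+\gamma$. For large $N$, properties (∗) and (5) give $u_x\in\operatorname{conv}(D\cap c)$ and $v_x\in\operatorname{conv}(O\cap c)$.

The vector $\sum\lambda_xu_x-\sum\mu_xv_x$ is a multiple of $e$ on which $w$ vanishes. So it is zero, contradicting Theorem 1.

**Step 4. An exact linear system.**

Take as unknowns a linear form $w'$ and an affine form $A_c'$ for each class. There are $n+(n+1)k^n$ scalar unknowns. For $x$ in a mixed fibre put
$$\theta'(x)=A'_c(\hat x),\qquad t'(x)=w'(x)-\theta'(x),$$
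where $c$ is the class of $\hat x$. For every tuple with defect in $V$ and all points in mixed fibres, impose
$$\sum_i\theta'(x_i)-\sum_j\theta'(y_j)-w'\Bigl(\sum_ia_i-\sum_jb_j\Bigr)\le0. \tag{7}$$
Also impose $t'\le0$ at the points of $P^+$ in mixed fibres, and $t'\ge0$ at the points of $P^-$ in mixed fibres.

This is a finite homogeneous system with coefficients $O(r)$, and it does not depend on $e$. By (5) and Steps 2 and 3, the forms $w,(A_c)$ satisfy it up to an error of $10\eta$.

Apply (L). As test forms take $w'(g)$, for $g$ in a basis of $V$ given by (C1), and $t'(\hat x)$, for all mixed fibres.

**Alternative (a).** There is a small integer solution with a nonzero test form. Define $D'$ by recolouring the mixed fibres. Points with $t'<0$ go into $D'$, points with $t'>0$ go into its complement, and all other points keep their colour. (This is a linear autarky in the sense of Kullmann [Ku].) The conditions on $P^\pm$ are preserved.

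Put $W=V\cap\ker w'$ and consider a $W$-violation of $D'$. Only mixed fibres were recoloured, so Step 2 applies, and all its points lie in mixed fibres of $D$. Since $w'$ vanishes on the defect, (7) says that
$$\sum_jt'(y_j)-\sum_it'(x_i)\le0.$$
But $t'(x_i)\le0\le t'(y_j)$, so all these values are zero. The tuple is therefore a $W$-violation of $D$. In particular, $D'$ is a solution.

Suppose $w'$ vanished on $V$. Then $t'$ would be constant on each mixed fibre and nonzero on at least one. So $D'$ would be $(V,r)$-controlled with fewer mixed fibres, contrary to the choice of $D$.

Thus $w'$ does not vanish on $V$. The lemma holds with $\ell=w'$ and $L=\max|\theta'|$.

**Alternative (b).** Put $t=w-\theta$ on the mixed fibres. There is a small $R$, independent of $e$, such that
$$|w(g)|\le R\varepsilon,\qquad |t(\hat x)|\le R\varepsilon$$
for all basis vectors $g$ and all mixed fibres.

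Some $w(g)$ is nonzero, and $\varepsilon$ was an arbitrary positive element of $w(\Lambda)$. So $w(\Lambda)$ is discrete. Rescale $w$ so that $w(\Lambda)=\mathbb Z$, and take $\varepsilon=1$.

The numbers $w(g)$ are now small integers. By Cramer's rule there are a small integer form $\ell$ and a small integer $m\ge1$ with $\ell=mw$ on $V$. On mixed fibres, the quantity
$$\ell(x)-mt(x)=\ell(\hat x)-mt(\hat x)$$
is small.

Take $D'=D$. By (5), item 2 of the lemma holds for a suitable small $L$. By (5) and Step 2, every point of a $W$-violation lies in a mixed fibre and has $|t|\le6\eta$. Enlarging $L$ gives item 3.

This completes the proofs of Lemma 3 and Theorem 2. ∎

## 4. Proof of Theorem A

We use the standard phase-space, or residuated-frame, construction [GJ]. For $B\subseteq\mathbb N^m$ and $u\in\mathbb N^m$, write $B_u=\{x\in\mathbb N^m:x+u\in B\}$.

**Lemma 4.** Let $\mathcal B$ be a family of subsets of $\mathbb N^m$ that is totally ordered by inclusion and closed under all maps $B\mapsto B_u$. Call intersections of members of $\mathcal B$ *closed*, and let $\operatorname{cl}$ be the associated closure operator. The closed sets form a bounded commutative residuated chain, with
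$$\operatorname{cl}X\cdot\operatorname{cl}Y=\operatorname{cl}(X+Y),\qquad 1=\operatorname{cl}\{0\},\qquad \operatorname{cl}X\to Z=\bigcap_{u\in X}Z_u .$$
If $\mathcal B=\{f_u:u\in\mathbb N^m\}$ for some set $f$, this chain is involutive with respect to $f$.

*Proof.* If $Z$ is closed, so is every $Z_u$. Hence $X+Y\subseteq Z$ implies $\operatorname{cl}X+\operatorname{cl}Y\subseteq Z$. The monoid and residuation laws follow. Intersections of members of a chain of sets again form a chain. In the last case every closed set has the form $X\to f$, and $\neg\neg\neg X=\neg X$ always holds. ∎

We also use the refinement property of $\mathbb N^m$. If $x+x'=y+y'$, there are $a,b,c,d\in\mathbb N^m$ with
$$x=a+b,\quad x'=d+c,\quad y=a+c,\quad y'=d+b. \tag{8}$$

MTL and IMTL reduce to UL and IUL by adding the premises $\top\to1$ and $f\to\bot$. So it suffices to treat UL and IUL.

Given $T$ and $\varphi$, let $\Phi_0$ consist of their subformulas and the four constants. For UL put $\Phi=\Phi_0$. For IUL put $\Phi=\Phi_0\cup\{\neg\alpha:\alpha\in\Phi_0\}$. Guess a total preorder $\sqsubseteq$ on $\Phi$ such that:

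- $\bot$ is least and $\top$ is greatest;
- each meet in $\Phi$ is equivalent to its smaller argument, and each join to its larger argument;
- $1\sqsubseteq\psi$ for all $\psi\in T$, and $1\not\sqsubseteq\varphi$.

We define a balanced system on $\mathbb N^\Phi\times\mathbb N^\Phi$. Identify multisets with vectors, and write $\Gamma\Rightarrow\alpha$ for the point $(\Gamma,\{\alpha\})$.

Put $\alpha\Rightarrow\beta$ into $P^+$ if $\alpha\sqsubseteq\beta$, and into $P^-$ otherwise. Also put all points $\bot,\alpha\Rightarrow\bot$ and $\top,\alpha\Rightarrow\top$ into $P^+$. Besides $(0,0;0,0)$, take the following rules whenever the formulas involved belong to $\Phi$.

1. *Cut:* $a_1=({\Rightarrow\alpha})$, $a_2=(\alpha\Rightarrow\beta)$ and $b_1=({\Rightarrow\beta})$.
2. The two rules $(a;b)$ and $(b;a)$ for each of these pairs $a,b$:
   - $(\alpha\cdot\beta\Rightarrow\gamma)$ and $(\alpha,\beta\Rightarrow\gamma)$;
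   - $(1\Rightarrow\gamma)$ and $({\Rightarrow\gamma})$;
   - $({\Rightarrow\alpha\to\beta})$ and $(\alpha\Rightarrow\beta)$;
   - for IUL only, $({\Rightarrow\alpha})$ and $(\neg\alpha\Rightarrow f)$.

By the definition of a solution, these rules apply with arbitrary additional antecedents. The system has polynomial size. By Theorem 2, it remains to show that $T\nvdash\varphi$ if and only if the system is solvable for some guess.

**From a countermodel to a solution.** Let $v$ be a countervaluation, and let $\sqsubseteq$ be the preorder it induces. Extend $v$ multiplicatively to multisets. Let $D$ consist of all points $(\Gamma,\varnothing)$ and all points $\Gamma\Rightarrow\alpha$ with $v(\Gamma)\le v(\alpha)$.

The conditions on $P^\pm$ hold. For rules 1 and 2, a point $x_i\in D$ with $x_i\ge a_i$ has the same second component as $a_i$. So these rules express valid laws of the chain.

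Suppose $x+x'=y+y'$ with $x,x'\in D$ and $y,y'\in O$. All four second components must then be singletons. We may assume that $x,y$ have the same succedent, and likewise $x',y'$. Apply (8) to the antecedents. We get $v(a)v(b)<v(a)v(c)$ and $v(d)v(c)<v(d)v(b)$. Hence $v(b)<v(c)<v(b)$, which is impossible. So $D$ is a solution.

**From a solution to a countermodel.** Given a solution $D$, let $\mathcal B$ consist of the sets
$$[\Delta\Rightarrow\beta]=\{\Gamma:(\Gamma,\Delta\Rightarrow\beta)\in D\}.$$
Two incomparable such sets would contradict 2-asummability. So Lemma 4 applies.

Put $v(\alpha)=[{\Rightarrow\alpha}]$. Since $(\alpha\Rightarrow\alpha)\in D$, cut gives $v(\alpha)=\operatorname{cl}\{\alpha\}$. Hence $v(\alpha)\subseteq v(\beta)$ exactly when $\alpha\sqsubseteq\beta$. So $v$ respects the meets and joins in $\Phi$. By the rules in item 2, it respects products, implications and $1$.

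By cut and induction on $\Gamma$, all points $\Gamma\Rightarrow\top$ and $\Gamma,\bot\Rightarrow\beta$ are in $D$. So $v(\top)$ and $v(\bot)$ are the bounds of the chain. Interpret $f$ as $v(f)$. For IUL, the last two pairs in item 2 show that every member of $\mathcal B$ has the form $[\Delta\Rightarrow f]$, so the chain is involutive.

Thus $v$ extends to a valuation under which $T$ holds and $\varphi$ fails. ∎

## 5. Proof of Theorem B

### 5.1 A constraint problem

Say that four bits *alternate* if they form $1010$ or $0101$. Then:

- $(1,b,c,d)$ does not alternate exactly when $c$ implies $b\vee d$;
- $(a,0,c,0)$ does not alternate exactly when $a$ and $c$ are not both $1$.

Given a 3-CNF, introduce a variable for each literal and for each of the constants $0,1$. Non-alternation of $(1,x,1,\bar x)$ and $(x,0,\bar x,0)$ makes $x$ and $\bar x$ complementary. Non-alternation of $(1,l_2,\bar l_1,l_3)$ then expresses the clause $l_1\vee l_2\vee l_3$.

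An instance of Succinct 3SAT therefore gives a circuit that maps the index of a constraint to the binary addresses of its four variables. Let $Z\in\{0,1\}^m$ list values for all wires of this circuit. Let $\Theta(Z)$ be a 3-CNF saying that all gates are evaluated correctly. For $h\in\mathbb Z/4$, let $\pi_h(Z)\in\{0,1\}^l$ list the wires carrying the $h$th address. Let $u_0,u_1$ be the addresses of the two constants.

The instance is satisfiable if and only if there is $g:\{0,1\}^l\to\{0,1\}$ such that
$$g(u_0)=0,\quad g(u_1)=1,\quad\text{and }\bigl(g(\pi_hZ)\bigr)_{h=1}^4\text{ does not alternate for any }Z\models\Theta. \tag{9}$$

### 5.2 Configurations

We realize each constraint as a parallelogram of lattice points, in such a way that all other parallelograms are harmless.

**Registers.** There are four registers $R_h$ of length $m$, and one register $U$ of length $l$. A register has a *slot* for each ordered pair $(i,j)$ of its positions. Each slot has four *tokens* of its own, asserting "bit $i$ is $\alpha$ and bit $j$ is $\beta$" for $\alpha,\beta\in\{0,1\}$. A string is stored by putting the true token into every slot. This encoding has the following property.

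**(†)** If two strings differ, the tokens that store the first but not the second determine the whole first string.

Indeed, if the strings differ at position $i$, these tokens include those in all slots $(i,j)$.

**States.** For each $h$ there is a sequence of states, called *branch $h$*. Each state has a set of occupied slots. In the initial state these are all slots of $R_h$ and $R_{h+1}$. The branch then proceeds, one slot at a time, to

1. empty $R_{h+1}$;
2. fill $U$;
3. empty $R_h$.

The four branches share their final state and are otherwise disjoint.

Each state has a $0/1$ *code*. The initial state of branch $h$ has code $c_h+c_{h+1}$, where $c_1,\dots,c_4$ are distinct unit vectors. Every other state is coded by a new unit vector of its own.

**Configurations.** A configuration is a $0/1$ vector consisting of the code of a state, exactly one token in each occupied slot, and no other tokens. It must satisfy the following consistency conditions.

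- In a nonfinal state of branch $h$, read the tokens of $R_h$ and $R_{h+1}$ as assertions about $Z$, and those of $U$ as assertions about $\pi_h(Z)$. No bit may be assigned both values, and no clause of $\Theta$ may have all its literals asserted false.
- In the final state, no bit of $U$ may be assigned both values.

Let $S$ be the set of configurations. It is defined by a polynomial-size CNF without auxiliary variables. Indeed, valid codes are described by such a CNF, and each remaining requirement is a set of clauses conditional on the one or two bits of a code.

In every configuration of branch $h$, either $R_h$ is full and stores some $Z\models\Theta$, or $U$ is full and stores some $u$. Define the *address* of the configuration to be $\pi_h(Z)$ or $u$, respectively. The two definitions agree when both apply. Every $U$-token of a configuration is true of its address. Write $y(u)$ for the final configuration with address $u$.

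**Moves.** Let $s,s'$ be consecutive states, and let $\tau$ be a token of the slot in which they differ. The vector
$$\operatorname{code}(s')-\operatorname{code}(s)\pm\tau$$
is a *move*, with sign $+$ if the slot is filled and $-$ if it is emptied. There are polynomially many moves.

Two configurations differing by this move have states $s$ and $s'$. They share a full $R_h$ or a full $U$, so they have the same address.

Call $X\subseteq S$ *good* if:

- $y(u_1)\in X$ and $y(u_0)\notin X$;
- two configurations differing by a move are both in $X$ or both outside it;
- $X+X$ is disjoint from $(S\setminus X)+(S\setminus X)$.

**Lemma 5.** A good set exists if and only if (9) has a solution.

*Proof.* For $Z\models\Theta$, let $x_h(Z)$ be the initial configuration of branch $h$ storing $Z$ in both registers. Moves connect it within $S$ to $y(\pi_hZ)$. Also,
$$x_1(Z)+x_3(Z)=x_2(Z)+x_4(Z).$$
So if $X$ is good, setting $g(u)=1$ exactly when $y(u)\in X$ solves (9).

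Conversely, let $g$ solve (9). Let $X$ consist of the configurations whose address has $g$-value $1$. Only the last condition needs proof. Suppose
$$x+x'=z+z',\qquad x,x'\in X,\quad z,z'\in S\setminus X.$$
Comparing codes leaves two possibilities.

The first is that the four states are the four initial states, with opposite branches on the same side. Comparing registers shows that all four configurations store the same $Z$. Then the bits $g(\pi_hZ)$ alternate, contrary to (9).

The second is that, after possibly exchanging $z$ and $z'$, the points $x,z$ have a common state $s$ and the points $x',z'$ have a common state $s'$. The addresses of $x$ and $z$ differ, and every token of $x$ absent from $z$ occurs in $z'$.

If $U$ is full in $s$, then (†) shows that $z'$ has the address of $x$. This is impossible. The case where $U$ is full in $s'$ is symmetric.

Otherwise $s$ lies in a branch $h$ with $R_h$ full, and $s'$ lies in a branch $h'$ with $R_{h'}$ full. By (†), $z'$ contains $R_h$-tokens that determine the whole string stored by $x$. Hence $h\in\{h',h'+1\}$. Symmetrically, $h'\in\{h,h+1\}$. In $\mathbb Z/4$ this forces $h=h'$. Again $z'$ has the address of $x$, a contradiction. ∎

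We now add slack coordinates:

- the complement of each bit;
- for each clause of the CNF defining $S$, its number of true literals minus one;
- one coordinate making the sum of all coordinates a fixed, polynomially bounded number $N$.

This is an injective affine map, and we transform the moves by its linear part. It preserves the notion of a good set. So we may assume that
$$S=\{x\in\mathbb N^n:Ax=b\},$$
where $A$ is an integer matrix whose first row consists of ones, and $b_1=N$. Every move $d$ has polynomially bounded entries and satisfies $Ad=0$. Write $d=d^+-d^-$ for its decomposition into positive and negative parts.

### 5.3 The formula

For $x\in\mathbb N^n$, let $p^x$ be the word $p_1^{x_1}\cdots p_n^{x_n}$. Put $w_i=p^{y(u_i)}$ for $i=0,1$. Let $\mathcal R$ consist of the length-preserving rewrite rules
$$p_ip_j\rightsquigarrow p_jp_i,\qquad p^{d^-}\rightsquigarrow p^{d^+},\qquad p^{d^+}\rightsquigarrow p^{d^-}\quad(d\text{ a move}).$$

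Let $s=\lceil N\log_2n\rceil$ and $J=N+s$. Take new variables $z_0,\dots,z_J$, and define
$$\tau_0=1\wedge\bigwedge_{(u\rightsquigarrow v)\in\mathcal R}v/u,\qquad \tau_{j+1}=z_j^2\wedge\bigwedge_{i=1}^n(p_iz_j)/p_i,$$
$$\Psi=\bigl(w_0/(z_Jw_1)\bigr)\vee\bigvee_{j=0}^Jz_j/\tau_j .$$
This formula is computable in polynomial time. It fails under a valuation in a residuated chain exactly when
$$z_Jw_1>w_0\qquad\text{and}\qquad z_j<\tau_j\quad(0\le j\le J). \tag{10}$$

**If $\Psi$ fails in a residuated chain, then a good set exists.**

Assume (10). Then $z_0\le1$, and $z_0u\le v$ for every rule $u\rightsquigarrow v$. Also
$$z_{j+1}\le z_j^2\le z_j,\qquad z_{j+1}p_i\le p_iz_j.$$
Put $\zeta=z_N$. Then $z_J\le\zeta^{2^s}$, and $\zeta a\le az_0$ for every word $a$ of length at most $N$. Hence $\zeta w\le w'$ whenever a word $w$ of length $N$ rewrites in one step to $w'$.

Let $Y_j$ be the set of words $w$ of length $N$ with $\zeta^jw>w_0$. These sets decrease, so $Y_j=Y_{j+1}$ for some $j\le n^N\le2^s$. This set contains $w_1$ but not $w_0$. It is closed under rewriting, because if $w\in Y_{j+1}$ rewrites to $w'$, then
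$$\zeta^jw'\ge\zeta^{j+1}w>w_0.$$
So membership in $Y_j$ does not depend on the order of the letters. It also follows that $X=\{x\in S:p^x\in Y_j\}$ satisfies the first two conditions for a good set.

If the third condition failed, (8) would give
$$\zeta^jp^ap^b>w_0\ge\zeta^jp^ap^c,\qquad \zeta^jp^dp^c>w_0\ge\zeta^jp^dp^b.$$
Then $p^b>p^c>p^b$, which is impossible. So $X$ is good.

**If a good set exists, then $\Psi$ fails in an IMTL-chain.**

Let $X$ be good, and put
$$D=X\cup\{x\in\mathbb N^n:Ax<_{\mathrm{lex}}b\}.$$
This set is downward closed, because the first row of $A$ consists of ones. It is also 2-asummable. Indeed, applying $A$ to a counterexample shows that all four of its points lie in $S$, contrary to the goodness of $X$.

The sets $O_u$ therefore form a chain. Apply Lemma 4 with $f=O$. Since $O$ is upward closed, it is the least closed set, and $\operatorname{cl}\{0\}=\mathbb N^n$. So we obtain an IMTL-chain.

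Interpret $p_i$ as the closure of the $i$th unit vector. Then $p^x$ has value $\operatorname{cl}\{x\}$, which is $\bot$ exactly when $x\in O$.

Let $d$ be a move and $u\in\mathbb N^n$. The points $u+d^-$ and $u+d^+$ have the same image under $A$. As $X$ is good, they have the same colour. Thus $p^{d^-}$ and $p^{d^+}$ have the same value. It follows that $\tau_0=1$, while $w_1>\bot=w_0$. Hence
$$\tau_0^{2^J}w_1\to w_0$$
is not a theorem of IMTL.

IMTL is complete for IMTL-chains on $[0,1]$ [EGGM]. So some valuation of the $p_i$ in such a chain has $\tau_0^{2^J}w_1>w_0$. Multiplication in this chain is left-continuous. We can therefore choose $z_J<\tau_0^{2^J}$ with $z_Jw_1>w_0$. Then, for $j=J-1,\dots,0$ in turn, we can choose $z_j<\tau_0^{2^j}$ with $z_j^2>z_{j+1}$.

In this chain $(p_iz_j)/p_i\ge z_j\ge z_j^2$, so $\tau_{j+1}=z_j^2$. Thus (10) holds.

Together with Lemma 5, this proves Theorem B. ∎

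## 6. The role of commutativity

Theorem A does not extend to $\mathbf{HpsUL}^*$, the logic of bounded residuated chains satisfying $ab\le1\iff ba\le1$. This follows directly from a theorem of Bludov and Glass [BG]: there is a finitely presented, two-sided totally orderable group $G$ with unsolvable word problem.

Adjoin bounds to $G$, with $\bot$ absorbing and $\top$ absorbing every element other than $\bot$. This gives a chain of the required kind. Take the relations of a finite monoid presentation of $G$ as premises. They entail $(u/v)\wedge(v/u)$ exactly when the words $u$ and $v$ are equal in $G$. So finite consequence in $\mathbf{HpsUL}^*$ is undecidable.

For theoremhood in $\mathbf{HpsUL}^*$ we have proved only the lower bound of Theorem B. Its decidability is not settled here.
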